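\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Question}{Question}
\newtheorem*{Notation}{Notation}
\newtheorem*{Setting}{Main Setting}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Large mass monopoles and Hermitian-Yang-Mills connections on the six-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinitely many Hermitian-Yang-Mills connections with holonomy $SU(2)$ on the trivial bundle over the nearly K\"ahler six-sphere, with energy tending to infinity. Thus there are infinitely many dilation invariant $SU(2)$ $G_2$-instantons on $\R^7$ with an isolated singularity. The connections are invariant under a circle action of large weight, and behave like monopoles of large mass: the curvature concentrates along a circle of pseudoholomorphic tori, and becomes abelian elsewhere.
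\end{abstract}

\section{Introduction and background}

Point singularities of $G_2$-instantons are modelled on solutions of a first order equation on the round sphere $M=S^6$. We solve this equation using the large mass limit of monopoles. The structure group is $SU(2)$. We identify $su(2)$ with the imaginary quaternions $\R^3$, so that $[a,b]=2a\times b$ and $|a|^2=-\frac12\operatorname{Tr}(a^2)$.

\subsection{Isolated singularities of $G_2$-instantons}

On $\R^7=\R\oplus\C^3$, with coordinates $(z_0,z_1,z_2,z_3)$, consider the $G_2$-form
\[
\phi=dz_0\wedge\frac i2\sum_{j=1}^3dz_j\wedge d\bar z_j+\re(dz_1\wedge dz_2\wedge dz_3).
\]
It induces the \emph{nearly K\"ahler structure} $(J,\omega,\Omega)$ on the unit sphere. At $p\in M$ we have $\omega(u,v)=\langle Ju,v\rangle=\phi(p,u,v)$, and $\Omega$ is the $(3,0)$-form with real part $\phi|_M$. The structure equations are
\begin{equation}\label{NK}
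d\omega=3\re\Omega,\qquad d\im\Omega=-2\omega^2.
\end{equation}
A connection over $M$ is called (pseudo) \emph{Hermitian-Yang-Mills} (HYM) if its curvature satisfies
\begin{equation}\label{HYM}
F\wedge\Omega=0,\qquad F\wedge\omega^2=0.
\end{equation}
In that case $*F=-F\wedge\omega$, so the connection is Yang-Mills by (\ref{NK}).

Equation (\ref{HYM}) holds exactly when the radial pullback to $\R^7\setminus\{0\}$ is a $G_2$-instanton, that is $F\wedge*\phi=0$. In Tian's compactness theory \cite{Tian}, dilation invariant instantons are the tangent cones at singular points. Thus the non-flat smooth solutions of (\ref{HYM}) are the tangent cones with an isolated singularity, and one needs to know them in order to understand the compactifications sought by Donaldson-Segal \cite{DS}.

The equation was studied by Bryant \cite{Bryant} and Xu \cite{Xu}, and its deformation theory by Charbonneau-Harland \cite{CH}. Examples on $S^6$ are very scarce. The canonical $G_2$-invariant connection on $TS^6$ is HYM with holonomy $SU(3)$, and it is rigid \cite{CH}. To our knowledge, all non-flat smooth examples in the literature are induced from this one, and the following question has been open.

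\begin{Question}\label{Q}
Does $S^6$ carry a non-flat HYM connection with structure group $SU(2)$? Is the energy of HYM connections on a fixed bundle over $S^6$ bounded?
\end{Question}

The usual tools do not apply. Since $J$ is not integrable there is no Donaldson-Uhlenbeck-Yau theorem, and $S^6$ is not the twistor space of a 4-manifold. Since $\omega$ is not closed, the energy is not a characteristic number.

\subsection{Large mass monopoles and circle actions}

Donaldson-Segal \cite{DS} predicted that monopoles of large mass $m$ concentrate along calibrated submanifolds of codimension three. Li \cite{Li} proved this for $G_2$ and Calabi-Yau monopoles on asymptotically conical manifolds; see also Parise-Pigati-Stern \cite{PPS} and Fadel-Oliveira \cite{FO}. Li's theory separates a solution into two parts. A thin nonabelian core carries energy of order $m$, and its Chern-Weil form converges to the calibrated cycle. The remaining field is asymptotically abelian, is controlled in $L^1$, and solves a linear equation with a Dirac singularity.

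We use this separation to construct solutions. Equation (\ref{HYM}) contains neither a Higgs field nor a large parameter, but a circle action supplies both.

\begin{eg}\label{model}
For $x\in\R^3$ put $r=|x|$ and $n=x/r$. The BPS monopole of charge one and mass $m$ is
\[
\Phi_m=\Big(m\coth 2mr-\frac1{2r}\Big)n,\qquad
B_m=-\frac12\Big(1-\frac{2mr}{\sinh 2mr}\Big)n\times dn.
\]
The connection $\mathbb B=B_m+\Phi_m\,d\theta$ on $(\R/2\pi\Z)\times\R^3$ is anti-self-dual for one of the two orientations, which we fix. With $|\cdot|_0$ the Euclidean norm, its curvature $\F$ satisfies
\begin{equation}\label{BPSenergy}
\int_{\R^3}|\F|_0^2\,dx=4\pi m.
\end{equation}
For $r\gg m^{-1}$, the only large term in $\mathbb B$ is $mn\,d\theta$. If $m$ is an \emph{integer}, then the gauge transformation $\exp(m\theta n)$ removes this term. In the new gauge the connection is bounded away from the core, and $m$ appears as the weight of the circle action on the bundle. This description still makes sense where the circle has fixed points.
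\end{eg}

\begin{rmk}
The interpretation of the weight as a mass is due to Atiyah \cite{Atiyah}, and was developed by Braam \cite{Braam}. Sibner-Sibner-Uhlenbeck \cite{SSU} used it to find non-minimal Yang-Mills connections on $S^4$.
\end{rmk}

\subsection{Solutions with large energy}

\begin{Setting}
Let
\[
\Sigma=\{z_0=0,\ |z_1|=|z_2|=|z_3|=3^{-1/2},\ z_1z_2z_3>0\}\subset M
\]
be the link of the Harvey-Lawson cone \cite{HL}. It is a pseudoholomorphic torus of area $4\pi^2/\sqrt3$. Let $g_\theta\in SU(3)$ act on $(z_1,z_2)$ by the real rotation matrix of angle $\theta/2$, and put
\[
\Sigma_\theta=g_\theta\Sigma,\qquad Y=\bigcup_{\theta\in\R/2\pi\Z}\Sigma_\theta.
\]
The mass $m$ is a large integer, and $\epsilon=m^{-1}$. No constant depends on $m$.
\end{Setting}

\begin{thm}\label{main}
For every sufficiently large integer $m$, there is a smooth HYM connection $A_m$ with holonomy $SU(2)$ on an $SU(2)$-bundle $P_m\to S^6$, with the following properties.
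\begin{enumerate}
\item (Topology) The bundle $P_m$ is trivial when $m$ is even.
\item (Energy) As $m\to\infty$, we have the weak convergence of measures
\[
m^{-1}|F_{A_m}|^2dvol\to4\pi\int_0^{2\pi}\mathcal H^2\lfloor_{\Sigma_\theta}\,d\theta.
\]
In particular $\int_{S^6}|F_{A_m}|^2=\big(32\pi^4/\sqrt3+o(1)\big)m$.
\item (Abelianization) The curvatures are bounded in $L^1$. Up to gauge, a subsequence converges in $C^1_{loc}(S^6\setminus Y)$ to a $U(1)$ HYM connection, whose line bundle has degree $\pm1$ on the small 2-spheres linking $Y$.
\end{enumerate}
\end{thm}

This answers both parts of Question \ref{Q}. The radial pullback of $A_m$ has energy $\frac13\int_{S^6}|F_{A_m}|^2$ in the unit ball, so we obtain:

\begin{cor}
The trivial $SU(2)$-bundle over $\R^7\setminus\{0\}$ carries infinitely many smooth irreducible dilation invariant $G_2$-instantons, no two of which are related by rotations and gauge transformations. Their energy densities at the origin are unbounded.
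\end{cor}

We place Example \ref{model} on the four directions transverse to the tori $\Sigma_\theta$, and perturb. There are two sources of obstructions: the deformations of the tori, and the constant solutions of the abelian equation. A reflection which reverses the circle eliminates both (Sections \ref{geometry} and \ref{initial}). We then correct the abelian field and the core alternately, to reach an error of high order in $\epsilon$ (Section \ref{approx}). A uniform $L^2$ estimate for the linearised operator gives an exact solution (Section \ref{exact}).

\begin{rmk}
Splitting off the zero modes of a model solution along a submanifold is familiar from the instanton gluing of Brendle \cite{Brendle} and Walpuski \cite{Walpuski}. High order approximations were used for monopoles in dimension three by Kottke-Singer \cite{KS}. The closest recent work is by Badran \cite{Badran}, who solves the second order Yang-Mills-Higgs equations near nondegenerate minimal submanifolds of codimension three. These results do not give solutions of (\ref{HYM}), and our proof does not depend on them. Apart from standard facts, we only quote the dimension of the space of monopole zero modes \cite{Taubes}, as stated in the Appendix.
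\end{rmk}

\section{Some geometry on the six-sphere}\label{geometry}

\begin{Notation}
We write $\norm{\cdot}$ for the $L^2$ norm, and $\mathfrak g_P$ for the adjoint bundle.
\end{Notation}

\subsection{An elliptic form of the equation}

Let $W=T^*M\oplus\R\oplus\R$, and define $\Pi:\Lambda^2\to W$ by
\[
\Pi(F)=\big(*(F\wedge\re\Omega),\ 0,\ \langle F,\omega\rangle\big).
\]
Its kernel consists of the primitive $(1,1)$-forms, so (\ref{HYM}) reads $\Pi(F)=0$. As usual (cf. \cite{Xu}\cite{CH}), we add a gauge condition and two auxiliary fields. For a connection $A$ and a section $\psi=(a,u_1,u_2)$ of $W\otimes\mathfrak g_P$, put
\begin{equation}\label{N}
\begin{split}
\mathcal N_A(\psi)&=\Pi(F_{A+a})+\big(d_{A+a}u_1+d_{A+a}^*(u_2\omega),\ d_A^*a,\ 0\big)\\
&=\Pi(F_A)+L_A\psi+Q(\psi,\psi).
\end{split}
\end{equation}
Here $L_A$ is linear, and $Q$ is an algebraic combination of Lie brackets. Since $\re\Omega$ is closed, $L_A$ is formally self-adjoint. Its leading part is $\sum\gamma(e^i)\nabla_{e_i}$, where
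\[
\gamma(\xi)(a,u_1,u_2)=\big(*(\xi\wedge a\wedge\re\Omega)+u_1\xi-u_2\iota_\xi\omega,\ -\langle\xi,a\rangle,\ \omega(\xi,a)\big).
\]
In a standard $SU(3)$-frame one sees that $\gamma(\xi)$ is skew and $\gamma(\xi)^2=-|\xi|^2$. Integration by parts therefore gives
\begin{equation}\label{Weitz}
\norm{\nabla_A\psi}^2\le2\norm{L_A\psi}^2+C\int_M(1+|F_A|)|\psi|^2.
\end{equation}
We write $L_{ab}$ for the untwisted operator on sections of $W$.

\begin{lem}\label{Bianchi}
The following hold.
\begin{enumerate}
\item We have $\norm{\Pi(F_{A+a})}^2\le C\norm{\mathcal N_A(\psi)}\big(\norm{\mathcal N_A(\psi)}+\norm{u_2}\big)$. In particular, if $\mathcal N_A(\psi)=0$ then $A+a$ is HYM.
\item The kernel of $L_{ab}$ consists of the sections $(0,u_1,u_2)$ with $u_1,u_2$ constant.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Item 1}. Let $A'=A+a$, $F=F_{A'}$ and $w=*(F\wedge\re\Omega)$. The $L^2$ pairing of $w$ with a 1-form $b$ is $\pm\int\langle b\wedge F\rangle\wedge\re\Omega$. For $b=d_{A'}u_1$ it vanishes, by the Bianchi identity and Stokes' theorem. Since $d^*\omega=0$, the form $b=d_{A'}^*(u_2\omega)$ equals $\pm Jd_{A'}u_2$, and the pairing is
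\[
\pm\int\langle d_{A'}u_2\wedge F\rangle\wedge\im\Omega=\pm2\int\langle u_2,F\rangle\wedge\omega^2.
\]
Pairing the first component of $\mathcal N_A(\psi)$ with $w$ now gives
\[
\norm w^2\le\norm{\mathcal N_A(\psi)}\norm w+C\norm{u_2}\norm{\langle F,\omega\rangle}.
\]
The claim follows, because $\langle F,\omega\rangle$ is the third component of $\mathcal N_A(\psi)$.

\textbf{Item 2}. If $L_{ab}\psi=0$, the same argument gives $\Pi(da)=0$. Then $*da=-da\wedge\omega$ is closed, so $da=0$. Together with $d^*a=0$ this forces $a=0$. Finally $du_1$ and $d^*(u_2\omega)$ are orthogonal in $L^2$ and have zero sum, so both vanish.
\end{proof}

\subsection{A circle of pseudoholomorphic tori}

Let $X$ be the vector field generating $g_\theta$, and let $Z$ generate the circle $K=\{\diag(e^{it},e^{it},e^{-2it})\}$. They generate a 2-torus $T\subset SU(3)$. The element $\tau=\diag(1,-1,-1)\in SU(3)$ preserves $Z$ and reverses $X$. Our symmetry group is
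\[
\Gamma=T\rtimes\langle\tau\rangle\subset G_2,
\]
and `invariant' will mean $\Gamma$-invariant. Define the $K$-invariant functions
\[
H_1=\re(2z_1z_2z_3),\quad H_2=\re\big((z_2^2-z_1^2)z_3\big),\quad H_3=\im\big((z_1^2+z_2^2)z_3\big).
\]
The rotation $g_\theta$ multiplies $H_1+iH_2$ by $e^{i\theta}$ and fixes $H_3$, while $\tau$ fixes $H_1$ and changes the signs of $H_2,H_3$. Hence the map
\[
h=\big(z_0,\ |z_3|^2-\tfrac13,\ H_3\big):M\to\R^3
\]
is $T$-invariant, and $h\circ\tau=Rh$ with $R=\diag(1,1,-1)$.

\begin{lem}\label{tori}
Zero is a regular value of $h$, and $h^{-1}(0)=Y$. The map $\theta=\arg(H_1+iH_2)$ fibres $Y$ over the circle, with fibres $\Sigma_\theta$. Their tangent planes are spanned by $Z$ and $JZ$. The functions $H_i$ are constant along the flow of $JZ$.
\end{lem}

\begin{proof}
The set $O=\{z_0=0,\ |z_3|^2=\frac13\}\simeq S^3\times S^1$ is cut out transversely. Every $K$-orbit in $O$ meets $\{z_3>0\}$. Put $w_1=\re z_1+i\im z_2$ and $w_2=\re z_2+i\im z_1$. When $z_3>0$,
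\[
H_1+iH_3=2z_3w_1w_2,\qquad H_2=z_3(|w_2|^2-|w_1|^2).
\]
This is a Hopf map. Thus $H=(H_1,H_2,H_3)$ is a submersion from $O$ onto a round 2-sphere, with connected fibres. On $\Sigma$ we have $H=(2\cdot3^{-3/2},0,0)$. So $\Sigma$ is a fibre, and the $\Sigma_\theta$ are the fibres over the equator $H_3=0$.

From $\langle JZ,\cdot\rangle=\phi(p,Z,\cdot)$, the flow of $JZ$ is
\begin{equation}\label{flow}
\begin{aligned}
\dot z_0&=1-z_0^2-3|z_3|^2,&\quad\dot z_1&=-z_0z_1+3i\bar z_2\bar z_3,\\
\dot z_3&=2z_0z_3,&\dot z_2&=-z_0z_2-3i\bar z_1\bar z_3.
\end{aligned}
\end{equation}
When $z_3>0$ this gives $\dot w_1=(-z_0-3iz_3)w_1$ and $\dot w_2=(-z_0+3iz_3)w_2$, so $\dot H=0$. By $K$-invariance and continuity, $\dot H=0$ everywhere. The flow also preserves $O$, hence each $\Sigma_\theta$.
\end{proof}

By (\ref{flow}), the time $y$ flow of $JZ$ acts on $\Sigma$ as $\diag(e^{i\sqrt3y},e^{-i\sqrt3y},1)$. Put $\ell=\pi/(2\sqrt3)$. The flow time identifies
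\[
Y/T\simeq\Sigma/K\simeq\R/2\ell\Z,
\]
and we write $y$ for the resulting circle valued function on $Y$. Since $\diag(i,-i,1)\in K\tau$, the element $\tau$ acts by $y\mapsto y+\ell$.

\subsection{Equivariant rigidity}

Let $N=TM|_Y/\langle Z,JZ\rangle$ be the rank four normal bundle of the tori. For an invariant vector field $s$ near $Y$, define a section $\mathcal Js$ of $N^*$ by
\[
\mathcal Js(v)=(\mathcal L_s\re\Omega)(v,Z,JZ).
\]
This is the linearisation of the pseudoholomorphic curve equation.

\begin{prop}\label{rigid}
The section $\mathcal Js$ depends only on the image of $s$ in $N$. For every $k\ge0$, the operator $\mathcal J$ is an isomorphism from the invariant $W^{k+1,2}$ sections of $N$ to the invariant $W^{k,2}$ sections of $N^*$.
\end{prop}

\begin{proof}
We have $\re\Omega(\cdot,Z,JZ)=0$ on all of $M$, and $[s,Z]=0$. Taking the Lie derivative along $s$ gives
\[
\mathcal Js(v)=\re\Omega(v,Z,[JZ,s]).
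\]
The form $\re\Omega(\cdot,Z,\cdot)$ is the real part of a complex volume form on $N$, so it is nondegenerate. It remains to study $s\mapsto[JZ,s]$ modulo $\langle Z,JZ\rangle$, and by invariance we may restrict to $\Sigma$.

The functions $q=(z_0,|z_3|,H_2,H_3)$ are $K$-invariant coordinates transverse to $\Sigma$. An invariant section of $N$ is the same as four functions $s_i=s(q_i)$ of $y$, where $s_1,s_2$ are $\ell$-periodic and $s_3,s_4$ are $\ell$-antiperiodic. By (\ref{flow}) and $\dot H=0$, the components of $[JZ,s]$ are
\[
\Big(s_1'+2\sqrt3\,s_2,\quad s_2'-\frac2{\sqrt3}s_1,\quad s_3',\quad s_4'\Big).
\]
The first pair is an oscillator of frequency $2$. It has no nonzero $\ell$-periodic solution, because $2\ell=\pi/\sqrt3\notin2\pi\Z$. The second pair has no nonzero antiperiodic solution. So this first order ODE operator is invertible.
\end{proof}

\section{Monopoles along the tori}\label{initial}

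\subsection{The initial connection}

Extend $\theta$ and $y$ to a neighbourhood of $Y$ by the nearest point projection $\mathrm{pr}$. Along $Y$ put $\lambda=|d\theta|$, and let $G$ be the Gram matrix of $dh_1,dh_2,dh_3$. Interpolating between $\mathrm{pr}^*(\lambda G^{-1/2})$ and the identity with an invariant cutoff, we obtain a positive definite matrix function $\Lambda$ on $M$. Set
\[
x=(x_1,x_2,x_3)=\pm\Lambda h:M\to\R^3.
\]
This map is $T$-invariant, satisfies $x\circ\tau=Rx$, and vanishes exactly on $Y$.

Write $x_0=\theta$. Along $Y$, the covectors $\lambda^{-1}dx_0,\ldots,\lambda^{-1}dx_3$ form an orthonormal frame of the $J$-invariant subspace $N^*\subset T^*M$. Since $Y$ is connected, we can choose the sign of $x$ so that the orientation in Example \ref{model} is the complex orientation of $N^*$.

Put $r=|x|$ and $\rho=(r^2+\epsilon^2)^{1/2}$ on $M$, and $n=x/r$ on $M\setminus Y$. For a small fixed $r_0$, the map $(\mathrm{pr},x)$ identifies $U=\{r<2r_0\}$ with $Y\times B^3_{2r_0}$. We write $\partial_0=X$ and $\partial_j=\partial/\partial x_j$. In $T$-invariant frames, $T$-invariant tensors on $U$ are functions of $(y,x)$. Fix a cutoff $\chi(r)$ which is one for $r\le r_0/2$ and zero for $r\ge r_0$, and let $\chi_1(r)=\chi(2r)$.

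Let $P=P_m$ be obtained from the trivial bundles over $U$ and $M\setminus Y$, using the transition function $g=\exp(m\theta n)$. We speak of the inner and outer trivialisations, with $A_{in}=g^{-1}A_{out}g+g^{-1}dg$. The connection $B_\infty=-\frac12n\times dn$ makes $n$ parallel, so $A_{out}=B_\infty$ corresponds to $A_{in}=B_\infty+mn\,d\theta$. We can therefore define a smooth connection by
\begin{equation}\label{Ahat}
\hat A=\begin{cases}
\chi\,\mathbb B+(1-\chi)(B_\infty+mn\,d\theta)&\text{on $U$, inner trivialisation},\\
B_\infty&\text{on $\{r>r_0\}$, outer trivialisation}.
\end{cases}
\end{equation}
Its curvature is denoted $\hat F$.

We lift the action of $\Gamma$ to $\mathfrak g_P$. An element of $T$ which shifts $\theta$ by $c$ acts by pullback in the inner trivialisation. In the outer one it acts by pullback followed by $\operatorname{Ad}(e^{-mcn})$, which is defined on all of $M\setminus Y$. The element $\tau$ acts in both trivialisations by pullback followed by $-R\in SO(3)$. Then $\hat A$ is invariant, while $n$ is $T$-invariant and \emph{changes sign} under $\tau$. This has two consequences.
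\begin{itemize}
\item A section $f\otimes n$ is invariant exactly when $f$ is $T$-invariant and $\tau^*f=-f$. We call such $f$ \emph{odd}. By Lemma \ref{Bianchi}, $L_{ab}$ is invertible on odd sections.
\item An invariant section $\psi$ of $W\otimes\mathfrak g_P$ satisfies
\[
\nabla_{\hat A,X}\psi=[\chi\Phi_m+(1-\chi)mn,\psi]+O(|\psi|).
\]
Hence its component $\psi^\perp$ orthogonal to $n$ obeys
\begin{equation}\label{massgap}
|\psi^\perp|\le C\epsilon\big(|\nabla_{\hat A}\psi|+|\psi|\big)\qquad\text{on }\{r\ge\epsilon\}.
\end{equation}
\end{itemize}

\subsection{The fibrewise operator}

Along $Y$, write $W=N^*\oplus W'$ orthogonally. At a point we have $\omega=\omega_N+e^5\wedge e^6$ and $\Omega=\Omega_N\wedge(e^5+ie^6)$, where $\omega_N,\re\Omega_N,\im\Omega_N$ is a standard basis of $\Lambda^+N^*$. It follows that
\begin{equation}\label{ASD}
\Pi(\Lambda^-N^*)=0,
\end{equation}
and that $\Pi/\sqrt2$ embeds $\Lambda^+N^*$ isometrically in $W'$. This identifies $W'$ with $\R\oplus\Lambda^+N^*$. For $\xi\in N^*$, the skew map $\gamma(\xi)$ interchanges $N^*$ and $W'$, and
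\[
\gamma(\xi)a=\big(-\langle\xi,a\rangle,\ \sqrt2(\xi\wedge a)^+\big),\qquad a\in N^*.
\]
So the frame $\lambda^{-1}dx_i$ trivialises $W|_Y$, in such a way that the matrices $\gamma_i=\gamma(\lambda^{-1}dx_i)$ are constant. We extend this trivialisation over $U$ by parallel transport along the rays in $B^3_{2r_0}$. On each fibre $\R^3$ we then have the same operator
\[
D=\sum_{i=0}^3\gamma_i\nabla_i,\qquad\nabla_0=[\Phi_m,\cdot],\quad\nabla_j=\partial_j+[B_m(\partial_j),\cdot].
\]
It is the sum of the monopole deformation operator and its adjoint. Its $L^2$ kernel is $\mathcal K=\{\iota_v\F:v\in\R^4\}$, which takes values in $N^*\otimes su(2)$ (see the Appendix).

Taylor expansion of the coefficients in $x$ shows that, on invariant sections over $\{\chi=1\}$,
\begin{equation}\label{expansion}
L_{\hat A}=\lambda D+\gamma(dy)|_Y\,\partial_y+\sum_{j=1}^3x_jE_j\nabla_{\hat A}+E_0.
\end{equation}
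Here $E_0,\ldots,E_3$ are smooth bundle maps independent of $m$, and $|_Y$ means that the coefficients are frozen at $x=0$.

\subsection{The Chern-Weil form and the motion of the tori}

We regard an invariant section $s$ of $N$ as the invariant vector field $\chi\sum_{i=0}^3s^i(y)\partial_i$ on $M$. Let $\varphi_s$ be its time one flow. We will keep the monopole core fixed and move the geometry instead. Accordingly, $\Pi_s,\mathcal N^s,L^s,Q^s$ denote the objects defined by the isomorphic structure $\varphi_s^*(\omega,\Omega)$. The derivative of $s\mapsto\Pi_s$ at zero is $\mathcal L_s\Pi$.

\begin{lem}\label{pairing}
There is a nowhere zero invariant function $\kappa$ on $Y$, independent of $m$, such that pointwise
\[
\big\langle(\mathcal L_s\Pi)|_Y(\F),\ \iota_v\F\big\rangle=\kappa\,|\F|_0^2\,\mathcal Js(v),\qquad v\in\R^4.
\]
\end{lem}

\begin{proof}
By (\ref{ASD}) the variation of the Hodge star does not contribute. So the first component of $(\mathcal L_s\Pi)|_Y(\F)$ is $*(\F\wedge\beta)$, where $\beta=\mathcal L_s\re\Omega$. The Chern-Weil form of the model is $\langle\F\wedge\F\rangle=-|\F|_0^2\,vol_0$, where $vol_0=\pm dx_0\wedge\cdots\wedge dx_3$. Up to a fixed sign, the pairing times $dvol$ equals
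\[
\langle\iota_v\F\wedge\F\rangle\wedge\beta=-\tfrac12|\F|_0^2\,\iota_vvol_0\wedge\beta=\tfrac12|\F|_0^2\,vol_0\wedge\iota_v\beta.
\]
Wedging with $vol_0$ restricts $\iota_v\beta$ to the plane $\langle Z,JZ\rangle$. This proves the formula with $\kappa=\pm\lambda^4/(2|Z|^2)$.
\end{proof}

\section{Approximate solutions}\label{approx}

\subsection{Abelian fields and core fields}

Fix a cutoff $\eta$ which is zero on $[0,1]$ and one on $[2,\infty)$, and write $\eta_\epsilon=\eta(r/\epsilon)$. The following classes consist of \emph{sequences} of smooth sections indexed by $m$. They are defined for any tensor bundle $E$ over $M$, including $W$. All bounds are required for all $j,\alpha,k$, with constants depending on these indices but not on $m$.

\begin{Def}
Let $\mu\in\R$.
\begin{enumerate}
\item (Abelian fields) $S^\mu_{ab}$ consists of the odd sections $f$ of $E$ with $|\partial_y^j\partial_x^\alpha f|\le C\rho^{\mu-|\alpha|}$ on $U$, and with all derivatives bounded on $\{r\ge r_0\}$.
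\item (Core fields) $\mathcal C$ consists of the invariant sections $c$ of $E\otimes\mathfrak g_P$ supported in $\{r\le r_0\}$, such that in the inner trivialisation
\[
|\partial_y^j(\epsilon\partial_x)^\alpha c|\le C(1+r/\epsilon)^{-k}.
\]
\item $S^\mu$ consists of the sums $\eta_\epsilon f\otimes n+\epsilon^\mu c$ with $f\in S^\mu_{ab}$ and $c\in\mathcal C$.
\item $\mathcal V$ consists of the invariant sections of $N$ which are bounded in every $C^k$ norm.
\end{enumerate}
\end{Def}

\begin{lem}\label{calculus}
These classes have the following properties.
\begin{enumerate}
\item For $b\ge0$ we have $S^{\mu+b}\subset S^\mu$ and $\epsilon^bS^\mu\subset S^{\mu+b}$.
\item Invariant tensor bundle maps which are bounded in every $C^k$ preserve $S^\mu$. Those which also vanish on $Y$ map $S^\mu$ into $S^{\mu+1}$.
\item We have $\nabla_{\hat A}S^\mu\subset S^{\mu-1}$ and $[S^\mu,S^{\mu'}]\subset\epsilon^{\mu+\mu'}\mathcal C$. For $f\in S^\mu_{ab}$ we have $f\otimes\nabla_{\hat A}(\eta_\epsilon n)\in\epsilon^{\mu-1}\mathcal C$.
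\item We have $\hat F\in S^{-2}$ and $\Pi(\hat F)\in S^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Items 1 and 2 follow from $\epsilon\le\rho\le C$ and Taylor's formula.

For item 3, all $\epsilon\partial_x$-derivatives of $\epsilon\hat A_{in}$ are bounded, and $[n,n]=0$. Moreover $\nabla_{\hat A}n=\chi\frac{2mr}{\sinh2mr}\,dn$ decays exponentially in $r/\epsilon$.

For item 4, on $\{r\ge\epsilon\}$ and in the outer trivialisation, $\hat A$ equals the fixed abelian connection $B_\infty-\frac\chi{2r}n\,d\theta$ up to terms decaying exponentially in $r/\epsilon$. On $\{r\le2\epsilon\}$ it is a rescaling of a fixed smooth monopole. Thus $\hat F\in S^{-2}$. Near $Y$, the curvature $\hat F=\F$ is a combination of the anti-self-dual forms in $dx_0,\ldots,dx_3$. Their images under $\Pi$ vanish on $Y$ by (\ref{ASD}), so item 2 applies.
\end{proof}

\subsection{The linear problem}

From now on $\delta=1/10$.

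\begin{lem}\label{abelian}
If $f\in S_{ab}^{-1-\delta}$, then $u=L_{ab}^{-1}f\in S_{ab}^{-\delta}$.
\end{lem}

\begin{proof}
The Green kernel of $L_{ab}$ is $O(\operatorname{dist}^{-5})$. Integrating first along $Y$, we get on $U$
\[
|u|\le C+C\int_{\R^3}|x-x'|^{-2}(|x'|^2+\epsilon^2)^{-(1+\delta)/2}\,dx'\le C\rho^{-\delta},
\]
and $u$ is bounded elsewhere. Interior estimates on balls of radius comparable to $\rho$ give $|\nabla^ku|\le C_k\rho^{-\delta-k}$. So far we have only used $|\nabla^kf|\le C_k\rho^{-1-\delta-k}$.

Let $\partial=\chi\partial_y$ act on components. Then
\[
L_{ab}\partial^ju=\partial^jf+\sum_{i<j}P_{ij}\partial^iu,
\]
where the $P_{ij}$ are fixed first order operators. By induction on $j$, the right side satisfies the bounds just used for $f$. The projection of $\partial^ju$ to $\ker L_{ab}$ is bounded, by integration by parts. The first paragraph therefore gives $|\nabla^k\partial^ju|\le C\rho^{-\delta-k}$.
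\end{proof}

\begin{prop}\label{parametrix}
For every $e\in S^{-1-\delta}$ with values in $W\otimes\mathfrak g_P$, there are $\psi\in S^{-\delta}$ and $s\in\epsilon^{1-\delta}\mathcal V$ such that
\[
L_{\hat A}\psi+(\mathcal L_s\Pi)(\hat F)-e\in\epsilon^{1-\delta}S^{-1-\delta}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1: the abelian field}. Write $e=\eta_\epsilon f\otimes n+\epsilon^{-1-\delta}c$, and let $u=L_{ab}^{-1}f$. By Lemmas \ref{calculus} and \ref{abelian}, the section $\psi_0=\eta_\epsilon u\otimes n$ lies in $S^{-\delta}$, and
\[
e-L_{\hat A}\psi_0=\epsilon^{1-\delta}e',\qquad e'\in\epsilon^{-2}\mathcal C.
\]

\textbf{Step 2: the zero modes}. Extend $e'$ by zero to $Y\times\R^3$. The formula
\[
\varpi(v)=\epsilon\int_{\R^3}\langle e',\iota_v\F\rangle\,dx
\]
defines an invariant section $\varpi$ of $N^*$, bounded in every $C^k$. By Prop. \ref{rigid} there is $s'\in\mathcal V$ with $4\pi\kappa\,\mathcal Js'=\varpi$. By Lemma \ref{pairing} and (\ref{BPSenergy}),
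\[
e''=e'-(\mathcal L_{s'}\Pi)|_Y(\F)
\]
is orthogonal to $\mathcal K$ on every fibre.

\textbf{Step 3: the core}. As a function of $x/\epsilon$, the section $\epsilon^2e''$ is bounded in the space $S^{-2}(\R^3)$ of the Appendix, and so are its $y$-derivatives. Item 2 of Lemma \ref{BPS} gives a solution of $\lambda Db=e''$, such that $\epsilon b$ is bounded in $S^{-1}(\R^3)$ in the same sense. After averaging over $\tau$ it is invariant, so $\chi_1b\in S^{-1}$.

Every term of (\ref{expansion}) except $\lambda D$ preserves $S^{-1}$. The terms caused by the cutoff vanish near $Y$. By item 2 of Lemma \ref{calculus}, we conclude that
\[
L_{\hat A}(\chi_1b)+(\mathcal L_{s'}\Pi)(\hat F)-e'\in S^{-1}\subset S^{-1-\delta}.
\]
Since $\epsilon^{1-\delta}S^{-1}\subset S^{-\delta}$, we can take $\psi=\psi_0+\epsilon^{1-\delta}\chi_1b$ and $s=\epsilon^{1-\delta}s'$.
\end{proof}

\subsection{Iteration}

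Suppose $A=\hat A+a$ with $a\in S^{-\delta}$. Then $F_A-\hat F\in S^{-1-\delta}$, so
\begin{equation}\label{curv}
|F_A-\hat F|\le C\rho^{-1-\delta},\qquad|F_A|\le C\rho^{-2},\qquad|\nabla_A^jF_A|\le C_j\epsilon^{-2-j}.
\end{equation}
We use the norms $\norm\psi_k=\sum_{j\le k}\epsilon^j\norm{\nabla_A^j\psi}$. After dilating $M$ by $\epsilon^{-1}$, the metric and the connection have uniformly bounded geometry. Hence the standard interpolation and Sobolev inequalities take the form
\begin{equation}\label{Sobolev}
\begin{gathered}
\norm\psi_5^2\le C\norm\psi\,\norm\psi_{10},\qquad\sup\big(|\psi|+\epsilon|\nabla_A\psi|\big)\le C\epsilon^{-3}\norm\psi_5,\\
\norm{\psi\otimes\psi'}_4\le C\epsilon^{-3}\norm\psi_4\norm{\psi'}_4.
\end{gathered}
\end{equation}

\begin{prop}\label{approxsol}
There are $a\in S^{-\delta}$ and $s\in\epsilon^{1-\delta}\mathcal V$ such that $A=\hat A+a$ satisfies $\norm{\Pi_s(F_A)}_5\le C\epsilon^{10}$.
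\end{prop}

\begin{proof}
Write
\[
\mathcal N^s_{\hat A}(\psi)=\Pi(\hat F)+L_{\hat A}\psi+(\mathcal L_s\Pi)(\hat F)+\mathcal R(\psi,s),
\]
where
\[
\mathcal R(\psi,s)=(\Pi_s-\Pi-\mathcal L_s\Pi)(\hat F)+(L^s_{\hat A}-L_{\hat A})\psi+Q^s(\psi,\psi).
\]
Put $\mathcal X=S^{-\delta}\times\epsilon^{1-\delta}\mathcal V$. Suppose that $(\psi,s)\in\mathcal X$ is changed by an element of $\epsilon^b\mathcal X$, where $b\ge0$. By Taylor's formula in $s$ and Lemma \ref{calculus}, the three terms of $\mathcal R$ change by elements of
\[
\epsilon^{b+2-2\delta}S^{-2},\qquad\epsilon^{b+1-\delta}S^{-1-\delta},\qquad\epsilon^{b-2\delta}\mathcal C,
\]
respectively. Each of these classes is contained in $\epsilon^{b+1-\delta}S^{-1-\delta}$.

Consequently, if $\mathcal N^s_{\hat A}(\psi)\in\epsilon^bS^{-1-\delta}$, then the correction supplied by Prop. \ref{parametrix} improves $b$ to $b+1-\delta$. By item 4 of Lemma \ref{calculus} we can start from $(\psi,s)=(0,0)$ with $b=0$. After fifty steps we have $(\psi,s)\in\mathcal X$ with $\norm{\mathcal N^s_{\hat A}(\psi)}\le C\epsilon^{45}$.

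Let $a$ be the first component of $\psi$. Since $\norm\psi\le C$, item 1 of Lemma \ref{Bianchi} gives $\norm{\Pi_s(F_A)}\le C\epsilon^{22}$. By (\ref{curv}) we also have $\norm{\Pi_s(F_A)}_{10}\le C\epsilon^{-2}$. The result follows by interpolation.
\end{proof}

\section{Exact solutions}\label{exact}

\subsection{Uniform invertibility}

Fix $A$ and $s$ from Prop. \ref{approxsol}, and let $L=L_A^s$. In this section, pairings on $M$ use the metric of $\varphi_s^*(\omega,\Omega)$, so that $L$ is self-adjoint. This structure differs from the original one by $O(\epsilon^{1-\delta})$ in every $C^k$ norm.

\begin{prop}\label{invert}
For large $m$, every invariant section $\psi$ of $W\otimes\mathfrak g_P$ satisfies $\norm\psi\le C\norm{L\psi}$.
\end{prop}

\begin{proof}
Otherwise, along a sequence $m\to\infty$ there are smooth invariant sections with $\norm\psi=1$ and $\norm{L\psi}\to0$.

\textbf{Step 1: reduction to the fibres}. Applying (\ref{Weitz}) to $\rho\psi$ and using (\ref{curv}), we get $\norm{\rho\nabla_A\psi}\le C$. Since $|a|\le C\rho^{-\delta}$, also
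\begin{equation}\label{weighted}
\norm{\rho\nabla_{\hat A}\psi}\le C.
\end{equation}
Moreover
\[
|(L-L_{\hat A})\psi|\le C\epsilon^{1-\delta}|\nabla_{\hat A}\psi|+C\epsilon^{-\delta}|\psi|,
\]
so $\norm{L_{\hat A}\psi}\le C\epsilon^{-\delta}$. Regard $\hat\psi=\chi_1\psi$ as a function on $(\R/2\ell\Z)\times\R^3$, with the measure $dy\,dx$. By (\ref{expansion}) and (\ref{weighted}),
\[
\norm{D\hat\psi+\lambda^{-1}\gamma(dy)|_Y\,\partial_y\hat\psi}\le C\epsilon^{-\delta}.
\]

Along $Y$ we have $dy=\beta(y)\,d\theta+\xi$, where $\xi\ne0$ is orthogonal to $N^*$. Thus $\lambda^{-1}\gamma(dy)=\beta\gamma_0+\gamma'$, where $\gamma'=\gamma'(y)$ is skew, invertible, and anticommutes with all the $\gamma_i$. In particular $\gamma_0\partial_y\hat\psi$ and $\gamma'\partial_y\hat\psi$ are pointwise orthogonal. Also $\gamma'D$ is a symmetric operator on each fibre, so integration by parts in $y$ gives
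\[
2\int\langle D\hat\psi,\gamma'\partial_y\hat\psi\rangle=-\int\langle D\hat\psi,(\partial_y\gamma')\hat\psi\rangle.
\]
Expanding the square, we obtain
\[
\norm{D\hat\psi+\beta\gamma_0\partial_y\hat\psi}^2+\norm{\gamma'\partial_y\hat\psi}^2\le C\epsilon^{-2\delta}+C\norm{D\hat\psi}.
\]
The left side is at least $C^{-1}\norm{D\hat\psi}^2$, whence $\norm{D\hat\psi}\le C\epsilon^{-\delta}$.

\textbf{Step 2: splitting off the zero modes}. For each $y$, let $\epsilon^{1/2}\iota_{\sigma(y)}\F$ be the orthogonal projection of $\hat\psi(y,\cdot)$ to $\mathcal K$ in $L^2(B^3_\epsilon)$. Then $\sigma$ is an invariant section of $N$, and $\norm\sigma_{L^2(Y)}\le C$ by scaling. We apply item 1 of Lemma \ref{BPS}, rescaled to mass $m$, on every fibre. Together with Step 1 this gives
\begin{equation}\label{split}
\psi=\epsilon^{1/2}\chi_1\iota_\sigma\F+\psi_1,\qquad\norm{\rho^{-1}\psi_1}\le C\epsilon^{-\delta}.
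\end{equation}

\textbf{Step 3: the zero modes are small}. By Prop. \ref{rigid}, there is an invariant section $t$ of $N$ with $\mathcal Jt(v)=\sum\sigma^iv^i$ and $\norm t_{W^{1,2}(Y)}\le C$. We regard $t$ as a vector field on $M$ as before, and write $|t|_1=|t|+|\partial_yt|$. Consider the test section
\[
\zeta=\epsilon^{1/2}(\iota_tF_A,0,0),
\]
which has $\norm\zeta\le C$ by (\ref{curv}). By the Bianchi identity, $d_A\iota_tF_A$ is the covariant Lie derivative $\mathcal L_tF_A$. Hence
\begin{equation}\label{Lzeta}
\epsilon^{-1/2}L\zeta=\mathcal L_t\big(\Pi_s(F_A)\big)-(\mathcal L_t\Pi_s)(F_A)+(0,\,d_A^*\iota_tF_A,\,0).
\end{equation}

By Prop. \ref{approxsol} and (\ref{Sobolev}), $\Pi_s(F_A)$ and its covariant derivative are $O(\epsilon^6)$ pointwise. Then $d_A^*F_A=O(\epsilon^6)$ too. Indeed, in the pulled back structure $*F_A+F_A\wedge\omega$ is a linear function of $\Pi_s(F_A)$, and $d_A(F_A\wedge\omega)=3F_A\wedge\re\Omega$. Thus (\ref{curv}) and (\ref{Lzeta}) give
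\[
|L\zeta|\le C\epsilon^{1/2}\rho^{-2}|t|_1.
\]
Since $\rho^{-1}$ is bounded in $L^2(B^3_{2r_0})$, we infer from (\ref{split}) that
\[
\Big|\int\langle\psi_1,L\zeta\rangle\Big|\le\norm{\rho^{-1}\psi_1}\,\norm{\rho L\zeta}\le C\epsilon^{1/2-\delta}.
\]

More precisely, the first component of (\ref{Lzeta}) agrees with that of $-(\mathcal L_t\Pi)|_Y(\F)$ up to $O(\rho^{-1-\delta}|t|_1)$ on the support of $\chi_1$. There the volume form is $(1+O(\rho^{1-\delta}))\lambda^{-3}dx\,dvol_Y$. The resulting errors in the pairing with $\epsilon^{1/2}\chi_1\iota_\sigma\F$ are bounded by $C\epsilon\int\rho^{-3-\delta}dx\le C\epsilon^{1-\delta}$. So Lemma \ref{pairing} and (\ref{BPSenergy}) give
\[
\int\langle\epsilon^{1/2}\chi_1\iota_\sigma\F,L\zeta\rangle=-4\pi\int_Y\kappa\lambda^{-3}\sum_i(\sigma^i)^2\,dvol_Y+O(\epsilon^{1-\delta}).
\]
On the other hand, $\int\langle\psi,L\zeta\rangle=\int\langle L\psi,\zeta\rangle\to0$. As $\kappa$ has constant sign, we conclude that $\norm\sigma_{L^2(Y)}\to0$. By (\ref{split}),
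\begin{equation}\label{inner}
\norm\psi_{L^2(\{r\le2\sqrt\epsilon\})}\le C\norm\sigma_{L^2(Y)}+C\epsilon^{1/2-\delta}\to0.
\end{equation}

\textbf{Step 4: the outer region}. By (\ref{massgap}) and (\ref{weighted}),
\[
\norm{\psi^\perp}_{L^2(\{r\ge\sqrt\epsilon\})}\le C\epsilon^{1/2}.
\]
To treat the component along $n$, let $\tilde\eta=\eta(r/\sqrt\epsilon)$ and $f=\tilde\eta\langle\psi,n\rangle$. This is an odd section of $W$, so we can solve $L_{ab}u=f$ with $\norm u_{W^{1,2}}\le C$. Hardy's inequality on the three dimensional fibres gives $\norm{u/r}\le C$.

On $\{r\ge\sqrt\epsilon\}$, the derivative $\nabla_An$ is smaller than any power of $\epsilon$, because $a\in S^{-\delta}$. Therefore
\[
L(\tilde\eta u\otimes n)=\tilde\eta f\otimes n+\gamma(d\tilde\eta)u\otimes n+o(1)\qquad\text{in }L^2.
\]
The second term is bounded in $L^2$, since $|d\tilde\eta|\le C/r$. It is supported in $\{r\le2\sqrt\epsilon\}$, so by (\ref{inner}) its pairing with $\psi$ tends to zero. Hence
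\[
\norm f^2=\int\langle L\psi,\tilde\eta u\otimes n\rangle+o(1)\to0.
\]
Together with (\ref{inner}) and the bound on $\psi^\perp$, this contradicts $\norm\psi=1$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Thm. \ref{main}]
\textbf{Existence}. The elliptic self-adjoint operator $L$ commutes with $\Gamma$, so by Prop. \ref{invert} it is invertible on invariant sections. Elliptic estimates at scale $\epsilon$ give
\[
\norm\psi_5\le C\big(\epsilon\norm{L\psi}_4+\norm\psi\big)\le C\norm{L\psi}_4.
\]
Consider the map
\[
\psi\mapsto-L^{-1}\big(\Pi_s(F_A)+Q^s(\psi,\psi)\big)
\]
on the invariant sections with $\norm\psi_5\le\epsilon^9$. By Prop. \ref{approxsol} and (\ref{Sobolev}), its values have norm at most $C\epsilon^{10}+C\epsilon^{15}$, and its Lipschitz constant is at most $C\epsilon^6$. For large $m$ it has a fixed point $\psi=(a',u_1,u_2)$. This solves $\mathcal N_A^s(\psi)=0$, and is smooth by elliptic regularity.

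By Lemma \ref{Bianchi}, $A'=A+a'$ is HYM for $\varphi_s^*(\omega,\Omega)$. Thus
\[
A_m=(\varphi_s^{-1})^*A'
\]
solves (\ref{HYM}). As $\varphi_s$ is isotopic to the identity, it lives on a bundle isomorphic to $P_m$. As $\varphi_s\to\mathrm{id}$ smoothly, it suffices to check items 2 and 3 for $A'$. By (\ref{Sobolev}), we have $|a'|+|\nabla_Aa'|\le C\epsilon^5$.

\textbf{Item 1}. Let $S$ be the suspension of the hypersurface $\{r=r_0\}$, and let $q:M\to S$ be the collapse map. Then $P_m$ is the pullback by $q$ of the bundle with clutching function $\exp(\theta n)^m$.

The 7-skeleton of $BSU(2)$ is $S^4$. By Freudenthal's theorem, $SU(2)$-bundles over complexes of dimension at most six are therefore classified by the stable cohomotopy group $\pi_s^4$. On a suspension, addition in this group corresponds to multiplication of clutching functions. Thus $[P_m]=m[P_1]$ in $\pi_s^4(S^6)=\Z/2$.

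\textbf{Item 2}. By (\ref{curv}), $F_{A'}-\hat F$ is bounded in $L^2$. The curvature $\hat F$ is bounded away from $Y$, and near $Y$
\[
|\hat F|^2dvol=(1+O(r))\,|\F|_0^2\,dx\ \lambda\,dvol_Y.
\]
The measures $m^{-1}|\F|_0^2dx$ converge to $4\pi$ times the Dirac mass at $x=0$. By the coarea formula, $\lambda\,dvol_Y=\int_0^{2\pi}\mathcal H^2\lfloor_{\Sigma_\theta}d\theta$. This proves item 2.

In particular $A_m$ is not flat. Its holonomy group is connected, since $M$ is simply connected. It cannot be $U(1)$, because an abelian Yang-Mills curvature is harmonic and $b_2(M)=0$. So the holonomy is $SU(2)$.

\textbf{Item 3}. The $L^1$ bound follows from $|F_{A'}|\le C\rho^{-2}$. On compact subsets of $M\setminus Y$, in the outer trivialisation,
\[
A'=B_\infty-\frac\chi{2r}\,n\,d\theta+f\otimes n+o(1)\quad\text{in }C^1,\qquad f\in S_{ab}^{-\delta}.
\]
By the Arzel\`a-Ascoli theorem, a subsequence converges to an HYM connection for which $n$ is parallel. On the linking spheres $n$ has degree $\pm1$, and so do its eigenline bundles.
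\end{proof}

\section{Discussions}

The construction starts from one very symmetric curve, and leaves the following questions open.

\begin{Question}
Does the nontrivial $SU(2)$-bundle over $S^6$ carry an HYM connection?
\end{Question}

We have not determined the topological type of $P_m$ for odd $m$. Other closed orbits of the flow (\ref{flow}) provide further tori on which one could try the same method.

\begin{Question}
Is the cone over $A_m$ the tangent cone at infinity of a smooth $G_2$-instanton on $\R^7$?
\end{Question}

For even $m$ there is no topological obstruction. A positive answer would show, by rescaling, that these singularities occur in limits of smooth $SU(2)$ instantons. The Harvey-Lawson cone has explicit special Lagrangian smoothings \cite{HL}, and their circle orbits are natural places to put the monopole core.

\section*{Appendix: Linear theory for the BPS monopole}
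\setcounter{thm}{0}
\renewcommand{\thethm}{A.\arabic{thm}}

Here $m=1$, and $D$ acts on functions from $\R^3$ to $(N^*\oplus W')\otimes su(2)$. Its restriction $\mathcal D$ to the first summand is the linearised Bogomolny operator together with the Coulomb gauge condition. Its restriction to the second summand is $\mathcal D^*$. We use the following theorem of Taubes \cite{Taubes} (see also \cite{AH}): \emph{at an $SU(2)$ monopole of charge $k$ on $\R^3$, the $L^2$ kernel of $\mathcal D$ has real dimension $4k$.}

The four sections $\iota_{\partial_i}\F$ are linearly independent elements of this kernel, so for $k=1$ they span it. In the formula
\begin{equation}\label{Dsquare}
D^2=-\sum_{i=0}^3\nabla_i^2+\sum_{i<j}\gamma_i\gamma_j[\F_{ij},\cdot],
\end{equation}
the curvature term vanishes on $W'$ by anti-self-duality. Thus $\mathcal D^*$ has no $L^2$ kernel, and the $L^2$ kernel of $D$ is $\mathcal K$.

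Let $\mathcal E$ be the completion of $C_c^\infty$ in the norm $\norm\psi_{\mathcal E}^2=\sum_{i=0}^3\norm{\nabla_i\psi}^2$. The inequalities of Kato, Hardy and Sobolev give
\[
\norm{\psi/r}+\norm\psi_{L^6}\le C\norm\psi_{\mathcal E}.
\]
Let $S^\mu(\R^3)$ be the Fr\'echet space of sums $\eta(r)f\otimes n+c$, where $|\partial^\alpha f|\le C_\alpha(1+r)^{\mu-|\alpha|}$ and $c$ is a Schwartz function. Note that $\mathcal K\subset S^{-2}(\R^3)\subset\mathcal E\cap L^2$.

\begin{lem}\label{BPS}
The operator $D$ has the following properties.
\begin{enumerate}
\item If $\psi\in\mathcal E$ is orthogonal to $\mathcal K$ in $L^2(B_1)$, then $\norm{\psi/r}+\norm\psi_{\mathcal E}\le C\norm{D\psi}$.
\item If $e\in S^{-2}(\R^3)$ is orthogonal to $\mathcal K$ in $L^2(\R^3)$, then $e=Db$ for some $b\in S^{-1}(\R^3)$ depending linearly and continuously on $e$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1: closed range}. The part of $\F$ orthogonal to $n$ decays exponentially. So for $r\ge1$, the quadratic form of the curvature term in (\ref{Dsquare}) is bounded by $Cr^{-2}|[\Phi_1,\psi]|^2+Ce^{-r}|\psi|^2$. Outside a large ball $B$ this can be absorbed, and
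\[
\norm\psi_{\mathcal E}\le C\norm{D\psi}+C\norm\psi_{L^2(B)}.
\]
By Rellich's theorem, $D:\mathcal E\to L^2$ has closed range. Since $D$ is formally self-adjoint, the range is $\mathcal K^\perp$.

\textbf{Step 2: decay}. Suppose $u\in\mathcal E$ and $Du$ is Schwartz. We claim that $u\in S^{-2}(\R^3)$. Since $u\in L^6$, interior estimates show that $u$ and all its derivatives tend to zero at infinity.

For $r\ge1$ write $u=u_0\otimes n+u^\perp$. Let $D_\infty$ be obtained from $D$ by replacing $B_1$ with $B_\infty$. It preserves this splitting, and $D-D_\infty$ decays exponentially. Hence $\sum_{j\ge1}\gamma_j\partial_ju_0$ and $D_\infty u^\perp$ decay rapidly with all their derivatives.

On $u^\perp$, the operator $D_\infty^2$ is the rough Laplacian plus $4|\Phi_1|^2+O(r^{-2})$. By Kato's inequality,
\[
\Big(1-\sum_{j=1}^3\partial_j^2\Big)|u^\perp|\le C_kr^{-k}
\]
for large $r$ and every $k$. The maximum principle and interior estimates show that $u^\perp$ decays rapidly with all its derivatives.

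The function $\eta(r)u_0$ tends to zero, and solves the flat Dirac equation with a Schwartz source. It is therefore the convolution of that source with the fundamental solution, which is homogeneous of degree $-2$. This proves the claim. The argument bounds each seminorm of $u$ by $\norm u_{\mathcal E}$ and finitely many seminorms of $Du$.

\textbf{Step 3: conclusion}. By Step 2 the kernel of $D$ in $\mathcal E$ lies in $L^2$, so it equals $\mathcal K$. The sections in item 1 form a closed complement to $\mathcal K$, and item 1 follows from Step 1.

For item 2, write $e=\eta f\otimes n+c$, taking $f=\eta\langle e,n\rangle$. Solve $\sum_{j\ge1}\gamma_j\partial_jb_0=f$ by convolution with the fundamental solution. Then $|b_0|\le C(1+r)^{-1}$, and scaled interior estimates give $\eta b_0\otimes n\in S^{-1}(\R^3)$. The remainder $e-D(\eta b_0\otimes n)$ is Schwartz. It is still orthogonal to $\mathcal K$, since the boundary term on the sphere of radius $r$ is $O(r^{-1})$. By Step 1 it equals $Du$ for a unique $u\in\mathcal E$ as in item 1, and $u\in S^{-2}(\R^3)$ by Step 2. We take $b=\eta b_0\otimes n+u$.
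\end{proof}

\end{document}
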